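\documentclass{amsart}
\usepackage{amssymb}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ro}{\varrho}
\newcommand{\la}{\lambda}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\gs}{\nabla^{\Sigma}}
\newcommand{\gh}{\nabla^{H}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fl}{\mathsf l}
\newcommand{\fy}{\mathsf y}
\newcommand{\fz}{\mathsf z}
\newcommand{\bl}{\mathbf l}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
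\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Alexandrov's theorem in Heisenberg groups]{Alexandrov's theorem \\ in the Heisenberg groups $\hh^n$, $n\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\geq 3$, a compact, connected, embedded $C^2$ hypersurface with constant mean curvature in the sub-Riemannian Heisenberg group $\hh^n$ is a Pansu sphere. No symmetry, convexity, umbilicity or stability is assumed.

The result comes from a sharp inequality of Heintze--Karcher type. If the boundary of a bounded region has mean curvature at least $H_0>0$, then its area $A$ and the enclosed volume $V$ satisfy $(2n+1)A\geq(2n+2)H_0V$. To obtain it we solve a quasilinear Dirichlet problem inside the region, and we build from the solution a vector field whose divergence has the optimal lower bound.
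\end{abstract}

\maketitle

\section{\textbf{Introduction}}

By a theorem of A.~D.~Alexandrov \cite{alex}, the only compact, connected, embedded hypersurfaces with constant mean curvature in Euclidean space are the round spheres. Thus balls are the only smooth critical points of the isoperimetric problem, and not merely its only minimizers. This paper deals with the corresponding question in the \emph{Heisenberg group} $\hh^n$ with its sub-Riemannian area. There the role of the round spheres is played by the rotationally invariant \emph{Pansu spheres} \cite{pansu}.

For $n=1$ the question was answered by M.~Ritor\'e and C.~Rosales \cite[Theorem~6.10]{rr}, who showed that a compact, connected $C^2$ surface in $\hh^1$ which is area-stationary under a volume constraint is a Pansu sphere. Their proof rests on two facts special to $\hh^1$: such a surface is ruled by geodesics, and its singular set has the structure found by J.-H.~Cheng, J.-F.~Hwang, A.~Malchiodi and P.~Yang \cite{chmy}. For $n\geq2$ there is no ruling. Alexandrov's method is not available either, since $\hh^n$ has no reflections across hypersurfaces.

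In higher dimensions, Pansu spheres have been characterized among compact hypersurfaces with constant mean curvature under additional hypotheses. Rotationally invariant hypersurfaces were classified in \cite{rr0}, and umbilic ones were treated by J.-H.~Cheng, H.-L.~Chiu, J.-F.~Hwang and P.~Yang \cite{cchy}. Recently W.-C.~Chen, W.-T.~Kao and C.-K.~Lien characterized Pansu spheres as the only \emph{stable} $C^2$ boundaries \cite{ckl}, and proved Pansu's isoperimetric conjecture \cite{ckl2}, \cite{ckl3}. The stable case in the Riemannian Heisenberg $3$-space is due to J.~M.~Espinar and P.~Mira \cite{em}. The rigidity arguments of \cite{ckl} and \cite{em} depend on the sign of the second variation of area, and so they do not apply to unstable critical points.

Our main result, Theorem~\ref{th:alexandrov}, needs none of these hypotheses:
\begin{quote}
\emph{For $n\geq3$, any compact, connected, embedded $C^2$ hypersurface in $\hh^n$ with constant mean curvature outside its singular set is a Pansu sphere.}
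\end{quote}
Along with it we prove in Theorem~\ref{th:volume} that a bounded region $\Om$ whose $C^2$ boundary $\Sg$ has mean curvature $H\geq H_0>0$ satisfies
\begin{equation}\label{eq:intro}
(2n+1)\,A(\Sg)\geq(2n+2)\,H_0\,V(\Om),
\end{equation}
with equality only for Pansu spheres. Our proof does not cover $n=2$, see Remark~\ref{re:two}.

The paper is organized as follows. Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:identities} collects some divergence identities on the level sets of a function. In Section~\ref{sec:fields} we introduce a family of vector fields depending on several functions of one variable, which we call a profile, and we compute their divergence. In Section~\ref{sec:profile} we exhibit a profile for which the divergence has the right lower bound. Section~\ref{sec:regular} modifies the construction so that it leads to a uniformly elliptic equation. The integral inequality is proved in Section~\ref{sec:hk}, and the main theorems in Section~\ref{sec:main}.

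Let us explain the argument and its sources.

When $H\equiv H_0$, equality in \eqref{eq:intro} is the Minkowski formula of \cite{rr}. Hence Alexandrov's theorem is the equality case of \eqref{eq:intro}. In Euclidean space this scheme goes back to R.~C.~Reilly \cite{reilly}, A.~Ros \cite{ros}, and S.~Montiel and A.~Ros \cite{mr}, and the inequality to E.~Heintze and H.~Karcher \cite{hk}. Like Reilly, we solve a Dirichlet problem in $\Om$ and integrate a Bochner formula. We read that formula on the level sets of the solution, as is done in \cite{am}.

The Euclidean computation cannot be repeated, for two reasons. The first is that a Pansu sphere has two different principal curvatures, so that the trace inequality for the shape operator is not sharp on it. This produces terms which are linear in the deviation from the sphere. We trade them for quadratic terms by adding vector fields tangent to the level sets. One of the identities used for this, \eqref{eq:divE}, is the shape divergence identity of \cite{ckl} when $H$ is constant. Another one, \eqref{eq:gauss}, plays the role that the commutation identity for the Reeb field has in A.~Greenleaf's eigenvalue estimate \cite{greenleaf}.

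The second reason is that dilations move a Pansu sphere with the unbounded speed $1+\alpha\arctan\alpha$, where $\alpha$ is the slope of the normal. This function was used by F.~Torralbo and F.~Urbano \cite{tu}, and later in \cite{ckl} and \cite{em}. It forces our weights to depend on $\alpha$, and then derivatives in a non-horizontal direction appear which the Bochner formula does not control. We remove them by means of \eqref{eq:commutator}, which expresses that the missing direction is a sum of brackets of horizontal directions \emph{tangent} to the hypersurface.

What is left is a pointwise inequality for a quadratic polynomial in the second derivatives of the solution. We reduce it, for all $n\geq3$ at once, to explicit inequalities in one real variable.

\section{\textbf{Preliminaries}}\label{sec:prelim}

The group $\hh^n$ is $\mathbb C^n\times\rr$ with the left invariant frame
\[
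X_i=\partial_{x_i}+y_i\,\partial_t,\qquad Y_i=\partial_{y_i}-x_i\,\partial_t,\qquad T=\partial_t,
\]
which we declare orthonormal. The volume $V$ is Lebesgue measure. The \emph{horizontal} vectors are the combinations of the $X_i$ and $Y_i$. We put $JX_i=Y_i$, $JY_i=-X_i$, $JT=0$, and denote by $\nabla$ the flat connection for which the frame is parallel. Then
\begin{equation}\label{eq:torsion}
[U_1,U_2]=\nabla_{U_1}U_2-\nabla_{U_2}U_1-2\ip{JU_1,U_2}\,T.
\end{equation}
Throughout the paper $n\geq3$ and
\[
N=2n-2,\qquad c=2n+1,\qquad Q=2n+2.
\]

Let $u$ be a $C^2$ function, with full gradient $Du$ and horizontal gradient $\gh u$. Where $w=|\gh u|$ is positive we define
\[
\nu=\frac{\gh u}{w},\qquad \alpha=\frac{Tu}{w},\qquad Z=J\nu,\qquad S=T-\alpha\nu .
\]
These depend only on the oriented level set $\Sg$ through the point. Boundaries are always oriented by the outer normal. The points of $\Sg$ with $w=0$ form its \emph{singular set} $\Sg_0$. On $\Sg-\Sg_0$ the tangent space is spanned by $S$, $Z$, and the $J$-invariant $N$-dimensional space $C$ of horizontal vectors orthogonal to $\nu$ and $Z$. We write $\gs$ for the component of the gradient in $C\oplus\rr Z$.

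The \emph{area element} $dA$ is the Riemannian one multiplied by $w/|Du|$, and $A(\Sg)=\int_\Sg dA$. Thus $(1+|\alpha|)\,dA$ is a finite measure when $\Sg$ is compact, and the flux of a field $\cX$ through $\Sg-\Sg_0$ is $\int\ip{\cX,\nu+\alpha T}\,dA$. By the coarea formula, the divergence with respect to $dA$ of a field $\cT$ tangent to the level sets is $\divv_\Sg\cT=w^{-1}\divv(w\cT)$.

From \eqref{eq:torsion} we get
\begin{equation}\label{eq:dnu}
\nabla_e\nu=Be-\alpha Je_C,\qquad \nabla_\nu\nu=\gs\log w-2\alpha Z,\qquad \nabla_T\nu=\frac{\gs(Tu)}{w}.
\end{equation}
Here $e\in C\oplus\rr Z$, the subscript $C$ denotes projection onto $C$, and $B$ is the symmetric \emph{shape operator} of \cite{ritore} and \cite{cchy}. The \emph{mean curvature} is $H=\tr B=\divv\nu$. Note that we do not divide the trace by $2n$. We decompose
\[
BZ=lZ+v,\quad v\in C,\qquad\qquad (B|_C)_C=k\,\mathrm{Id}+B_++B_-,
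\]
where $B_+$ is traceless and commutes with $J$, and $B_-$ anticommutes with $J$. Hence $H=Nk+l$. We also set
\[
E=BZ-HZ=v-NkZ,\qquad q=|B|^2+4Z\alpha+Q\alpha^2 .
\]

Suppose that $w=0$ and $Tu\neq0$ at a point. By \eqref{eq:torsion}, the horizontal derivative of $\gh u$ has invertible skew part there, so its rank is at least $n$. Therefore, near that point,
\begin{equation}\label{eq:rank}
\{w\leq\delta\}\ \text{has measure}\ O(\delta^n),
\end{equation}
both in $\hh^n$ and in the level set. The bound is uniform under small $C^2$ perturbations of $u$.

The unit \emph{Pansu sphere} is $\{2|t|=\arccos|z|+|z|\sqrt{1-|z|^2}\}$, and it has $H=2n$. A Pansu sphere is its image by a left translation and a dilation $(z,t)\mapsto(rz,r^2t)$. We will use two known facts.

\begin{proposition}\label{prop:known}
Let $\Om\subset\hh^n$ be a bounded open set with $C^2$ boundary $\Sg$.
\begin{itemize}
\item[(i)] \emph{(Minkowski formula, \cite[\S4]{rr}, \cite[\S3.1]{ckl})} If $H$ is constant on $\Sg-\Sg_0$, then $cA(\Sg)=QHV(\Om)$.
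\item[(ii)] \emph{(\cite[Proposition~2.2]{ckl})} If $B=\mathrm{Id}+Z\otimes Z$ and $\gs\arctan\alpha=-Z$ on $\Sg-\Sg_0$, then every component of $\Sg$ is a left translate of the unit Pansu sphere.
\end{itemize}
\end{proposition}

Finally, for $a\in\rr$ we put
\[
\theta=\arctan a,\qquad b=\frac1{1+a^2},\qquad f=1+a\theta,\qquad \eta=2\theta+a\theta^2,\qquad \chi=(\theta-a)\,b .
\]
Direct differentiation gives
\begin{equation}\label{eq:f}
\begin{gathered}
f'=\theta+ab,\qquad f''=2b^2,\qquad af'=f-b,\qquad a\eta=f^2-1,\\
\eta=ff'+\chi,\qquad \eta-a\eta'=2\chi,\qquad \eta'-(f')^2=b(1+b).
\end{gathered}
\end{equation}
For $a\geq0$ we have
\begin{equation}\label{eq:fbounds}
\begin{gathered}
2-b\leq f\leq b^{-1},\qquad f'\leq2\theta,\qquad 2\theta^2\leq f^2-1,\qquad 3a^2b\leq f,\\
0\leq a-\theta\leq\min\Big\{\frac{af}5,\ \frac{\theta}{4b},\ a(1-b)\Big\},\qquad 5\theta^2\leq f^2 .
\end{gathered}
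\end{equation}
The last inequality follows from $f/\theta=1/\theta+\tan\theta\geq1/\theta+2\theta+1-\pi/2$. The others follow from $a\sqrt b\leq\theta\leq a$.

\section{\textbf{Divergence identities on level sets}}\label{sec:identities}

In this section $u$ is smooth and $w>0$. For a $1$-form $\mu$ we denote by $\mu_C\in C$ the vector dual to $\mu|_C$, and we put $\tr d\mu=\frac12\sum_i d\mu(e_i,Je_i)$, where $\{e_i\}$ is an orthonormal basis of $C$.

Let $\cY$ be any vector field. Commuting derivatives in $\cY(\divv\nu)$ by means of \eqref{eq:torsion}, we obtain
\begin{equation}\label{eq:bochner}
\divv(\nabla_\cY\nu-H\cY)+H\divv\cY=\sum_e\ip{\nabla_{\nabla_e\cY}\,\nu,e}+2\ip{J\cY,\nabla_T\nu},
\end{equation}
where $e$ runs over an orthonormal basis of $C\oplus\rr Z$.

\begin{lemma}\label{lem:identities}
For any $1$-form $\mu$ we have
\begin{gather}
\divv_\Sg Z=2n\alpha,\label{eq:divZ}\\
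\divv_\Sg E=-N\alpha H,\label{eq:divE}\\
N\mu(S)=\mu(E)+\tr d\mu+\divv_\Sg(J\mu_C),\label{eq:commutator}\\
N(Z\alpha+\alpha^2+kl-k^2)=|v|^2+|B_+|^2-|B_-|^2+\divv_\Sg(Jv).\label{eq:gauss}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:dnu}, a horizontal tangent field satisfies $\divv_\Sg\cT=\sum_e\ip{\nabla_e\cT,e}+2\alpha\ip{\cT,Z}$. This gives \eqref{eq:divZ}.

Take $\cY=wZ$ in \eqref{eq:bochner}. The left side is $w(\divv_\Sg E+2n\alpha H)$. Since $\nabla_eZ=J(\nabla_e\nu)_C-\ip{Be,Z}\nu$, the right side is $w$ times
\[
\ip{BZ,\gs\log w}+2\alpha Nk-\ip{BZ,\nabla_\nu\nu}=2\alpha H.
\]
This proves \eqref{eq:divE}.

Next, $\divv_\Sg(J\mu_C)=-\sum_i\ip{\nabla_{e_i}\mu_C,Je_i}-\mu(v)$. By \eqref{eq:dnu},
\[
\sum_i\ip{\nabla_{e_i}\mu_C,Je_i}=\sum_i(\nabla_{e_i}\mu)(Je_i)-Nk\,\mu(Z)+N\alpha\,\mu(\nu).
\]
By \eqref{eq:torsion} the sum on the right is $\tr d\mu-N\mu(T)$, and \eqref{eq:commutator} follows.

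Finally we apply \eqref{eq:commutator} to $\mu=\ip{\nabla\nu,Z}$. Here $\mu_C=v$, $\mu(E)=|v|^2-Nkl$ and $\mu(S)=Z\alpha+2\alpha^2$. Moreover $d\mu(U_1,U_2)=2\ip{J\nabla_{U_1}\nu,\nabla_{U_2}\nu}$, so that $\tr d\mu=Nk^2+|B_+|^2-|B_-|^2+N\alpha^2$. This is \eqref{eq:gauss}.
\end{proof}

\begin{lemma}\label{lem:bochner}
Let $\cY=w(W\nu+\bar\eta\,T)$, where $W$ and $\bar\eta$ are smooth functions, and let $m=w(W+\alpha\bar\eta)$. Then
\begin{gather}
\divv\big(\nabla_\cY\nu-H\cY+2wW\alpha Z\big)=-H\divv\cY+w\,(Wq+\cG_1),\label{eq:bochner2}\\
\divv\cY=wWH+\nu(m)+w\,S(\bar\eta),\label{eq:divY}
\end{gather}
where
\begin{equation}\label{eq:G1}
\begin{aligned}
\cG_1&=w^{-2}\big(\ip{\gs(wW),\gs w}+\ip{\gs(w\bar\eta),\gs(Tu)}\big)\\
&=\ip{\gs\bar\eta,\gs\alpha}-\ip{\gs m,\gs(1/w)}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:dnu}, the right side of \eqref{eq:bochner} is $w$ times
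\[
W(|B|^2-N\alpha^2+2Z\alpha)-2\alpha\,Z(W)+\cG_1 .
\]
Adding $\divv_\Sg(2W\alpha Z)$ we get \eqref{eq:bochner2}. From $\nu(Tu)=Tw$ we obtain
\begin{equation}\label{eq:nualpha}
\nu(\alpha)=S(\log w),\qquad \divv(wS)=-\alpha wH.
\end{equation}
As $\cY=m\nu+w\bar\eta S$, this gives \eqref{eq:divY}.
\end{proof}

For $W=1$ and $\bar\eta=0$, equation \eqref{eq:bochner2} is the known formula for the variation of the mean curvature:
\begin{equation}\label{eq:jacobi}
w^{-1}\nu(H)=-L(1/w),\qquad L=\divv_\Sg\gs+q .
\end{equation}

\section{\textbf{The vector field associated to a profile}}\label{sec:fields}

A \emph{profile} consists of positive functions $\vp,\ro,M$ and real functions $h,\psi,g,\varpi$ of a parameter $\tau$. A dot denotes $d/d\tau$. We write
\[
W=M\vp,\qquad U=\frac W{\ro^2},\qquad p=-\frac{\dot\vp}{\vp},\qquad j=\frac{\dot\ro}{\ro},\qquad \omega=\frac{\dot W}{W}.
\]
We require that $p>j\geq0$, and that both $\vp$ and $\vp\ro$ decrease from $+\infty$ to $0$.

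Let $r=r(u)$ be a positive function. At each point where $w>0$, the equations
\begin{equation}\label{eq:tau}
a=r\ro(\tau)\,\alpha,\qquad w\,\vp(\tau)\,f(a)=1
\end{equation}
determine $\tau$ and $a$. From now on $\theta,b,f,\eta,\chi$ are evaluated at this $a$. We define
\begin{gather*}
m=Mf,\qquad x=\frac{m\dot h+\dot\psi}{M\big((p+\omega)f+jaf'\big)},\qquad \xi=\ro x,\qquad H_*=\frac{h+x}{r},\\
\mu=r^2W\big(\mu_\tau\,d\tau-\xi\, b(1+b)\,da\big),\qquad \mu_\tau=\ro\eta\dot h-\xi\big((\omega+j)\eta+pff'\big),
\end{gather*}
and the vector fields
\begin{gather}
\cY=r^2Ww\,(\nu+r\ro\eta\,T),\qquad F=r^{-1}h\,\cY+r\psi\,\nu,\notag\\
\cT=(r^2W\alpha+rg\ro\theta)Z+r^2\varpi\theta E-\tfrac1NJ(r^2Wv+\mu_C),\notag\\
\cX=F-H\cY+\nabla_\cY\nu+w\cT.\label{eq:X}
\end{gather}
The last two terms of $\cX$ are tangent to the level sets. So the flux density of $\cX$ through a level set where $r=1$ is $(h-H)m+\psi$, and the only curvature it involves is $H$.

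The construction does not depend on the choice of the parameter $\tau$. It is also compatible with dilations, provided $u$ and $r$ are rescaled as lengths; this leaves $r'=dr/du$ unchanged. Hence it suffices to compute $\divv\cX$ at a point where $r=1$. We put $\la=H/(2n)$ and measure the deviation from a Pansu sphere by
\begin{align*}
\fl&=\ro\,(l-2\la), & \fy&=1+\ro b\,Z(a), & \fz&=\ro\,Z(\tau),\\
\bl&=\ro\,v, & \by&=\ro b\,(\gs a)_C, & \bz&=\ro\,(\gs\tau)_C .
\end{align*}
The coefficients that will appear are
\begin{gather*}
k_1=\frac\varpi W-\frac{\xi(1+b)}N,\qquad k_2=\frac{\theta\dot\varpi}W+\frac{\mu_\tau}N,\qquad k_3=(\omega+2j)(\theta-a),\\
\Theta=p(p+\omega)f^2-j(\omega+j)(f^2-1),\qquad G=g-N\la\varpi/\ro,\\
\cD=\psi-hm-xM(3f-b),
\end{gather*}
together with the function $\varkappa$ such that $d\mu=Wb\,\varkappa\,d\tau\wedge da$ on the level set.

\begin{proposition}\label{prop:formula}
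At a point where $r=1$ we have
\begin{equation}\label{eq:main}
\divv\cX=2nQ+(H_*-H)\divv\cY+w\,\cP,
\end{equation}
with $\cP=\cP_0+U\,(l_0\fl+y_0\fy+z_0\fz+\cQ)$, where
\begin{align*}
\cP_0&=r'\cD+H(\vp f\psi-Wx)-2nQ\vp f+cW\la^2-\la Wx(1+b)+G(2nf-c),\\
l_0&=\ro\la-k_1,\\
Uy_0&=G-2U+\la Wx(1+b),\\
Uz_0&=\theta\big(\dot g+jg-U(\omega+2j)\big)-NU\ro\la k_2,\\
\cQ&=(1+\tfrac1N)^2\,\fl^2+(2+a^2)\fy^2+\Theta\fz^2+k_1\fl\fy+k_2\fl\fz+k_3\fy\fz\\
&\quad+(2+\tfrac1N)|\bl|^2+(2+a^2)|\by|^2+\Theta|\bz|^2+k_1\ip{\bl,\by}+k_2\ip{\bl,\bz}+k_3\ip{\by,\bz}\\
&\quad-\tfrac\omega N\ip{\bz,J\bl}+\tfrac\varkappa N\ip{J\bz,\by}+\ro^2\big((1+\tfrac1N)|B_+|^2+(1-\tfrac1N)|B_-|^2\big).
\end{align*}
\end{proposition}

\begin{proof}
We use Lemma~\ref{lem:bochner} with $\bar\eta=W\ro\eta$. By \eqref{eq:f} and \eqref{eq:tau} the two definitions of $m$ agree.

Suppose first that $r\equiv1$. By \eqref{eq:divY},
\[
\divv F-H_*\divv\cY=(\psi-xWw)H+(m\,dh+d\psi-x\,dm)(\nu)+w\,(\bar\eta\,dh-x\,d\bar\eta)(S).
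\]
The function $x$ was chosen so that $m\,dh+d\psi-x\,dm=-\xi Mf'\,d\alpha$. By \eqref{eq:nualpha}, the last two terms are then $w$ times the value at $S$ of
\[
\bar\eta\,dh-x\,d\bar\eta+\xi Mf'\,d(\vp f),
\]
and this form is $\mu$ by \eqref{eq:f}.

When $r$ is not constant we must add $wr'$ times $\partial_r(rhm+r\psi)-H_*\partial_r(r^2m)$, the derivatives being taken at fixed $Du$. This factor equals $\psi-(h+2x)m-xMaf'=\cD$.

Now we add \eqref{eq:bochner2} and use \eqref{eq:commutator}. We get \eqref{eq:main} with
\begin{equation}\label{eq:P}
\begin{aligned}
\cP&=r'\cD+H(\vp f\psi-Wx)-2nQ\vp f+Wq+\cG_1+\tfrac1N\big(\mu(E)+\tr d\mu\big)\\
&\quad+\divv_\Sg\big((g\ro\theta-W\alpha)Z+\varpi\theta E-\tfrac1NWJv\big).
\end{aligned}
\end{equation}
It remains to expand these terms. Observe that $\ro^2Z\alpha=(\fy-1)/b-ja\fz$ and $\ro E=(\fl-N\ro\la)Z+\bl$. From \eqref{eq:gauss},
\begin{align*}
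\ro^2\big(q-\tfrac1N\divv_\Sg Jv\big)&=c\,(\ro^2\la^2+a^2)+3\ro^2Z\alpha+\ro\la\fl+(1+\tfrac1N)^2\fl^2+(2+\tfrac1N)|\bl|^2\\
&\quad+\ro^2\big((1+\tfrac1N)|B_+|^2+(1-\tfrac1N)|B_-|^2\big).
\end{align*}
From \eqref{eq:G1} and \eqref{eq:f},
\[
\cG_1=W\big(\Theta|\gs\tau|^2+(\omega+2j)\chi\ip{\gs\tau,\gs a}+b(1+b)|\gs a|^2\big).
\]
From \eqref{eq:divZ} and \eqref{eq:divE},
\begin{align*}
\divv_\Sg(W\alpha Z)&=U\,(\ro^2Z\alpha+\omega a\fz+2na^2),\\
\divv_\Sg(g\ro\theta Z)&=g\,(\fy+2nf-c)+\theta(\dot g+jg)\,\fz,\\
\ro^2\divv_\Sg(\varpi\theta E)&=\varpi\big(\fl(\fy-1)+\ip{\bl,\by}-N\ro\la(\fy+2nf-c)\big)\\
&\quad+\theta\dot\varpi\big((\fl-N\ro\la)\fz+\ip{\bl,\bz}\big).
\end{align*}
Finally $\tr d\mu=U\varkappa\ip{J\bz,\by}$ and
\[
\mu(E)=U(\fl-N\ro\la)\big(\mu_\tau\fz-\xi(1+b)(\fy-1)\big)+U\ip{\bl,\mu_\tau\bz-\xi(1+b)\by}.
\]
Substitution in \eqref{eq:P} gives the statement.
\end{proof}

The first line of $\cQ$ will be called its \emph{scalar part}. The rest of $\cQ$ is not coupled to the linear terms, and for it we have a simple criterion.

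\begin{lemma}\label{lem:vector}
Suppose that $|k_1|\leq1.2$, $k_2^2+\omega^2/N^2\leq1.47\,\Theta$, $k_3^2\leq a^2\Theta$ and $\varkappa^2\leq4.2\,N^2\Theta$. Then the last two lines of $\cQ$ are bounded below by a fixed positive multiple of their diagonal terms.
\end{lemma}

\begin{proof}
The terms involving only $\bl$ and $\by$ add up to at least $1.28|\bl|^2+(1.5+a^2)|\by|^2$. By the Cauchy--Schwarz inequality it is enough to note that
\[
\frac{k_2^2+\omega^2/N^2}{5.12\,\Theta}+\frac{k_3^2+\varkappa^2/N^2}{(6+4a^2)\,\Theta}\leq\frac{1.47}{5.12}+\frac{4.2}{6}<0.99 .\qedhere
\]
\end{proof}

For the scalar part we will use that, when $k_1^2<8\beta$,
\begin{equation}\label{eq:two}
\beta\fl^2+k_1\fl\fy+2\fy^2+l_0\fl+y_0\fy\geq-\frac{\beta y_0^2-k_1l_0y_0+2l_0^2}{8\beta-k_1^2}.
\end{equation}
When $k_1^2<2\beta$, the left side is also at least
\begin{equation}\label{eq:twobis}
-\frac{y_0^2}6-\frac{l_0^2}{4\beta-2k_1^2}.
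\end{equation}

\section{\textbf{A profile with nonnegative remainder}}\label{sec:profile}

The differential equation of Section~\ref{sec:regular} will take care of the difference $H-H_*$. So in this section we assume that
\[
r=r'=1\qquad\text{and}\qquad H=H_*,
\]
and we look for a profile with $\cP\geq0$. The coefficients of Proposition~\ref{prop:formula} are even in $a$, except for $k_2$, $k_3$ and $z_0$, which are odd. Hence we may take $a\geq0$ in all estimates.

The profile has two branches. They meet at the point
\[
\vp=\ro=M=\varpi=1,\qquad h=g=2n,\qquad \psi=c,
\]
which corresponds to the foliation by concentric Pansu spheres. The particular formulas have no geometric meaning. They were chosen so that every estimate ends in an inequality between explicit rational functions of one variable. All decimals are exact rational numbers.

\subsection*{Small gradients}
The \emph{lower branch} is defined for $0<s\leq1$. We put $t=1-s$, $\tau=\log s^2$, and
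\begin{gather*}
M=s^2,\qquad \ro=\frac{2s}{1+s^2},\qquad \vp=\frac{1+2s}{3s\ro},\\
x_0=\frac{\min\{2t,6/5\}}{s},\qquad I=\int_s^1 2s\,x_0\,ds\leq2t^2,\\
h=2n,\qquad \psi=c-I,\qquad \varpi=W\ro,\qquad g=M+\vp(1+I)+NW .
\end{gather*}

\begin{proposition}\label{prop:lower}
On the lower branch $\cP\geq0$, and $\cQ$ is bounded below by a fixed positive multiple of its diagonal terms.
\end{proposition}

\begin{proof}
We have $6W=(1+s^2)(1+2s)$, $p+\omega=1$, and
\[
j=\frac{1-s^2}{2(1+s^2)},\qquad \gamma:=p-j=\frac1{2(1+2s)},\qquad \Theta\geq\max\{p,\ \gamma(1+j)f^2\}.
\]
Put $\iota=1/(f+jaf')$ and $\xi_0=\ro x_0$. Then
\[
x=x_0\iota,\qquad \iota\leq1/f,\qquad (1+j)f\iota=1+jb\iota,\qquad \xi_0\leq\frac{2.4}{1+s^2}.
\]
Moreover
\begin{gather*}
\mu_\tau=-\xi\big((1+j)ff'+(1-\gamma)\chi\big),\qquad k_2=\ro(1-\gamma)\theta+\mu_\tau/N,\\
k_1=\ro-\xi(1+b)/N,\qquad l_0=\xi/(2n)+\xi(1+b)/N .
\end{gather*}

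\emph{Step 1: the quadratic coefficients.} Clearly $-4.8/N\leq k_1\leq1$. The two terms of $k_2$ have opposite signs, and $|\mu_\tau|\leq2(1+j)\xi_0\theta$. We have $\gamma\geq1/6$, $(1+j)(1+2s)\xi_0^2\leq12$ and $(1+j-\gamma)^2\leq5.25\,\gamma(1+j)$. Hence \eqref{eq:fbounds} gives
\begin{equation}\label{eq:klower}
k_2^2\leq\max\Big\{\frac56,\frac{19.2}{N^2}\Big\}\,\Theta,\qquad k_3^2\leq0.21\,a^2\Theta,\qquad \omega^2\leq\frac{25}6\,\Theta .
\end{equation}
Differentiating $\mu$ and using \eqref{eq:f}, we find
\[
\varkappa=(1+b)\iota\big(\ro|\dot x_0|-\xi\,|dj/d\tau|\,af'\big)+2b\xi(\gamma f+jb)-\xi\iota\,\partial_a(1/\iota)\big(jf'-(1-\gamma)(a-\theta)\big).
\]
Here $0\leq a\iota\,\partial_a(1/\iota)\leq1$, $|dj/d\tau|\leq1/4$ and $\xi_0\leq2\ro|\dot x_0|$. By \eqref{eq:fbounds}, the positive terms add up to at most $(3-b)\iota\ro|\dot x_0|+2p\xi_0$, and the negative ones to at most $(\frac12+2j)\xi_0$ in absolute value. Therefore
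\[
|\varkappa|\leq2\ro|\dot x_0|+2p\xi_0=
\begin{cases}2.4\,(1+2p)/(1+s^2),&s<0.4,\\ 4\,(1+2pt)/(1+s^2),&s>0.4.\end{cases}
\]
On the intervals $(0,0.4)$, $(0.4,0.7)$ and $(0.7,1)$, the function $p$ takes values in $[0.63,1]$, $[0.379,0.64]$ and $[1/6,0.38]$, respectively. In each case we get $\varkappa^2\leq67p\leq67\Theta$. So Lemma~\ref{lem:vector} applies.

\emph{Step 2: the scalar part.} We minimize in $\fz$ and use
\[
(k_2\fl+k_3\fy+z_0)^2\leq\tfrac94k_2^2\fl^2+18k_3^2\fy^2+2z_0^2 .
\]
By \eqref{eq:klower} we are left with $-z_0^2/(2\Theta)$ plus the left side of \eqref{eq:two}, where $\beta=0.8875$ if $N=4$, and $\beta=0.53$ if $N\geq6$. In these two cases $0\leq l_0\leq2\xi/3$ and $0\leq l_0\leq11\xi/24$, respectively. We will see in Step~3 that $y_0\geq0$.

We apply \eqref{eq:two} if $k_1\geq0$, and \eqref{eq:twobis} if $k_1<0$. For $s\geq0.4$ the second case occurs only when $N=4$, and then $k_1\geq-1/2$. It follows that the scalar part is uniformly positive definite, and that
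\begin{equation}\label{eq:cost}
\cP\geq\cP_0-\frac{Uy_0^2}6-\kappa_0Wx^2-\frac{Uz_0^2}{2\Theta},\qquad
\kappa_0=\begin{cases}0.67,&s<0.4,\\0.15,&s\geq0.4.\end{cases}
\end{equation}

\emph{Step 3: the terms of \eqref{eq:cost}.} Substituting the profile we get
\begin{align*}
\cP_0&=c\,\big[xf\vp(1-M)-(1-M)(\vp-1)-I\vp\big]+xf\big(3(W-M)-\vp I\big)-I\\
&\quad-(W-M)bx-Wx^2\Big(1+\frac b{2n}-\frac1{4n^2}\Big).
\end{align*}
Let $\vartheta=\min\{1,3/(5t)\}$, so that $x_0=2\vartheta t/s$. Note that $6(W-M)=t(1+3s-2s^2)$ and $(1+s)(1+3s-2s^2)\leq8W$. Hence the square bracket is at least
\[
\frac{t^2W}{s^3}\Big(\frac{2\vartheta(1+s)}{1+j}-\frac{10s}3\Big)\geq0 .
\]
So we may replace $c$ by $7$. The last parenthesis in $\cP_0$ is at most $41/36$. By \eqref{eq:fbounds},
\[
\iota^2-b\iota\leq ab(a-\theta)/f^2\leq1/15 .
\]
Using also $I\leq2t^2$ and $2\iota\leq1+\iota^2$, we obtain
\begin{equation}\label{eq:P0lower}
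\frac{s^3}{t^2}\big(\cP_0-\kappa_0Wx^2\big)\geq\vartheta p_1\,\frac{1+j(\iota^2-\frac1{15})}{1+j}-p_2-p_3\,\frac{1+\iota^2}2-\Big(\frac{41}{36}+\kappa_0\Big)p_4\,\iota^2,
\end{equation}
where
\begin{align*}
3p_1&=5+19s+26s^2+28s^3+12s^4, & 3p_3&=s^2+3s^3-2s^4,\\
6p_2&=21s+56s^2+33s^3+14s^4, & 3p_4&=2s+4s^2+2s^3+4s^4 .
\end{align*}

Next,
\[
Uy_0=\frac{tW}{2s^2}\,g_1+Wx\Big(\la(1+b)-\frac N{2n}\Big),\qquad g_1:=\frac{2s^2}{tW}\big(M+\vp(1+I)-2U\big).
\]
For $s\geq0.4$,
\[
g_1=\frac{5+7s-2s^2+4s^3+s^4+3s^5+2s^6}{(1+s^2)(1+2s)}.
\]
For $s<0.4$ this expression is an upper bound for $g_1$, and $g_1\geq0$ because $2U\leq\vp$. Thus $y_0\geq0$. The fraction is at most $\bar g=5-\frac83s+s^4$, since the numerator of the difference is $\frac13st(1+6s+16s^2-3s^4-6s^5)$. Let
\[
R_0=\frac{1+2s}{1+s^2}\leq\min\Big\{\frac{13}8,\ 2-\frac s2\Big\}.
\]
As $\la\leq1+x_0/6$ and $N/(2n)\geq2/3$, the Cauchy--Schwarz inequality gives
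\begin{equation}\label{eq:ycost}
\frac{s^3}{t^2}\,\frac{Uy_0^2}6\leq\frac{sR_0}{36}\Big(\bar g+\frac83(1+s)\iota\Big)^2\leq\frac{sR_0}{36}\Big(\frac{23}3+s^4\Big)^2\iota^2+\frac{4s}3\,(1-\iota^2).
\end{equation}
In the last step we used $R_0\,\bar g\,(\frac{23}3+s^4)\leq48$.

Finally $Uz_0=\theta\,(Wx_0\zeta-Z_1)$, where
\begin{align*}
Z_1&=\gamma\vp(1+I)+U(1+j-\gamma)-(1+j)M,\\
\theta\zeta&=\la\iota\big((1+j)ff'+(1-\gamma)\chi\big)-\theta-(1-\gamma)\theta\iota N/(2n).
\end{align*}
We have $\theta\zeta\geq f'-\theta-(\theta-\chi)/f=0$ and $\zeta\leq2\la(1+j)-1$. Hence
\[
0\leq\frac{6s\ro}t\,Wx_0\zeta\leq\frac43(1+2s)\Big(\frac{17}4-s\Big).
\]
On the other hand,
\begin{gather*}
\frac{6s\ro}t\,Z_1=\frac It+\frac{3+s^2}4\,(1+s+\Pi),\\
\Pi=\frac{1+3s+6s^2+12s^3-9s^4-3s^5-2s^6}{(1+s^2)^2}.
\end{gather*}
On $[0,0.4]$ we have $1+3s\leq\Pi\leq1+5s$, and so $6s\ro Z_1/t$ lies between $2.7+3s$ and $4+3s$. On $[0.4,1]$ we have $2\leq\Pi\leq3.4$, and so it lies between $3.8$ and $5.4$. It follows that $\hat Z=6s\ro\,|Wx_0\zeta-Z_1|/t$ is at most $4+3.5s$ on the first interval, and at most $\frac{28}{15}+10s-\frac83s^2$ on the second. Since $24W\gamma(1+j)=3+s^2$, we get from \eqref{eq:fbounds}
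\begin{equation}\label{eq:zcost}
\frac{s^3}{t^2}\,\frac{Uz_0^2}{2\Theta}\leq\frac{s\hat Z^2}{3(3+s^2)}\,\frac{\theta^2}{f^2}\leq b_2\,\min\Big\{1,\frac52(1-\iota^2)\Big\},
\end{equation}
where $b_2=0.36s+0.74s^2$ for $s<0.4$, and $b_2=1.6s^2$ for $s\geq0.4$.

\emph{Step 4: conclusion.} By \eqref{eq:cost}--\eqref{eq:zcost},
\[
\frac{s^3}{t^2}\,\cP\geq b_1\iota^2+b_0(1-\iota^2)-b_2\min\Big\{1,\frac52(1-\iota^2)\Big\},
\]
where
\begin{align*}
b_1&=\vartheta p_1-0.15-p_2-p_3-\Big(\frac{41}{36}+\kappa_0\Big)p_4-\frac{sR_0}{36}\Big(\frac{23}3+s^4\Big)^2,\\
b_0&=\vartheta p_1\,\frac{29+31s^2}{45+15s^2}-p_2-\frac{p_3}2-\frac{4s}3 .
\end{align*}
In $b_1$ we have used $j/(1+j)\leq t/2$ and $tp_1\leq4.5$. The lower bound is piecewise affine in $\iota^2\in[0,1]$, with a corner at $3/5$. So it suffices to show that
\begin{equation}\label{eq:three}
b_1\geq0,\qquad b_0-b_2\geq0,\qquad 3b_1+2b_0-5b_2\geq0 .
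\end{equation}

On $[0.4,1]$ the fraction in $b_0$ is at least $0.52+0.46s$. Together with $R_0\leq2-s/2$ this gives
\begin{align*}
b_1&\geq1.51-1.3s-1.91s^2+1.9s^3,\\
b_0&\geq0.86-0.78s-2.08s^2+2.84s^3+4.37s^4+1.84s^5 .
\end{align*}
With these polynomials, the three expressions in \eqref{eq:three} exceed $0.17$, $0.22$ and $0.23$.

On $[0,0.4]$ the fraction is at least $0.644+0.45s^2$, and
\[
\vartheta p_1\geq1+4.8s+10s^2+15.6s^3+18s^4+18s^5 .
\]
Together with $R_0\leq13/8$ this gives
\begin{align*}
b_1&\geq0.85-2.59s-2.08s^2+7.89s^3+13.9s^4,\\
b_0&\geq0.64-1.75s-2.61s^2+6.2s^3+14s^4+18.6s^5 .
\end{align*}
Now the three expressions exceed $0.2$, $0.02$ and $0.1$. The proposition is proved.
\end{proof}

\subsection*{Large gradients}
The \emph{upper branch} is defined for $0<\la\leq1$. We put $\tau=t=1-\la$ and
\begin{gather*}
M=1+16t+\frac{3t^2(1+2\la)}{2\la^2},\qquad e=\int_0^tM\,dt=t+8t^2+\frac{3t^3}{2\la},\qquad \vp=\la(1-t^3),\\
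\ro=\varpi=1,\qquad \psi=c,\qquad h=2n\Big(\la+\frac eM\Big),\qquad g=W+1+N\la+Nt\vp .
\end{gather*}
Then $x=-2ne/M$ and $H_*=2n\la$, so that the parameter $\la$ agrees with $H/(2n)$.

\begin{proposition}\label{prop:upper}
On the upper branch $\cP\geq t^2f$, and $\cQ$ is bounded below by a fixed positive multiple of its diagonal terms.
\end{proposition}

\begin{proof}
We have
\begin{gather*}
\la^2M=1+14t-26.5t^2+13t^3\in[1,3.25],\qquad \la e=t+7t^2-6.5t^3\leq2.9\,t,\\
W=(1+t+t^2)\la^2M,\qquad \dot M=13+3\la^{-3},\qquad -\dot\vp=\la(1+t+4t^2)\leq1.25 .
\end{gather*}
From these expressions one gets
\[
p(p+\omega)\geq4.6,\qquad \omega^2\leq14.1\,p(p+\omega),\qquad \frac{pe}M\leq2.4,\qquad \frac1W+\frac{3e}M\leq1.1 .
\]
Here $\Theta=p(p+\omega)f^2$, $k_2=xp\chi/N$ and $\varkappa=2n\,(1+b-2bf\,pe/M)$. As $2n/N\leq3/2$, we deduce from \eqref{eq:fbounds} that
\[
0\leq k_1\leq1.1,\qquad k_2^2\leq0.036\,\Theta,\qquad k_3^2\leq0.57\,a^2\Theta,\qquad |\varkappa|\leq4.2\,Nf .
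\]
So Lemma~\ref{lem:vector} applies.

In the scalar part we minimize in $\fz$ and use $(k_2\fl+k_3\fy+z_0)^2\leq4k_2^2\fl^2+4k_3^2\fy^2+2z_0^2$. Then we apply \eqref{eq:twobis} with $\beta=(1+1/N)^2-0.036$. Since $4\beta-2k_1^2\geq10/n$, the scalar part is uniformly positive definite and
\begin{equation}\label{eq:costupper}
\cP\geq\cP_0-\frac{Wy_0^2}6-\frac n{10}\,Wl_0^2-\frac{Wz_0^2}{2\Theta}.
\end{equation}

Substituting the profile we get
\[
\cP_0=t^2(4n^2S_2+2nS_1-S_0)+2nP_1(f-1)+2ne(1-\la\vp)(1-b),
\]
where
\begin{align*}
S_2&=\vp\,(7-6.5t),\\
S_1&=-7+12.5t-14t^2+26.5t^3-12.5t^4,\\
S_0&=(1+t+t^2)(31-69t+52.5t^2-13t^3)>0,\\
P_1&=2e-M\la t^3+1-\vp-3t\vp\geq\frac{t^2}{\la}\,(16-13t-t\la^2M)\geq t^2 .
\end{align*}
The linear coefficients are
\begin{align*}
Wy_0&=1-W+Nt\vp-2n\la e\vp(1+b),\\
Wl_0&=W\la-1-(2n/N)(1+b)\,e\vp,\\
Wz_0&=-N\theta\,(1-\vp-t\dot\vp)-2n\la e\dot\vp\chi .
\end{align*}
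The first is nonpositive and has largest modulus when $b=1$. Hence $|Wy_0|\leq tY$, with
\[
Y=\frac{W-1}t+2\vp+2n\vp\,(1+14t-13t^2).
\]
As $1\leq(2n/N)(1+b)\leq3$, the second satisfies $|Wl_0|\leq t(13-11t)$. For the third we have $|Wz_0|\leq3.31\cdot2nt\theta$. Since $W\Theta=\dot M|\dot\vp|f^2$ and
\[
\dot M|\dot\vp|\vp=(13\la^3+3)(1+t+4t^2)(1+t+t^2)\geq15,
\]
the last term in \eqref{eq:costupper} is at most $4n^2t^2\vp/13$.

It is therefore enough to prove that
\[
4n^2S_2+2nS_1-S_0-\Big[\frac{Y^2}{6W}+\frac{n(13-11t)^2}{10W}+\frac{4n^2\vp}{13}\Big]\geq1 .
\]
The left side is a quadratic polynomial in $n$. Its constant term is negative. Its leading coefficient is at least $4\vp\,(7-6.5t-\frac1{13}-3.9\la^2)\geq0$. So its quotient by $n$ is increasing, and we only have to consider $n=3$. In that case
\begin{align*}
36S_2+6S_1-S_0&=179-373t+135.5t^2-63.5t^3+371.5t^4-221t^5,\\
Y&=23+64.5t-161.5t^2+56.5t^3-63t^4+162t^5-78t^6 .
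\end{align*}
For $t\leq0.3$ we have $W\geq1+11t$ and $Y\leq\min\{23+65t,30\}$. Then the bracket is at most $141.7-235t$, and the first polynomial exceeds this by more than $6$. For $t\geq0.3$ we have $W\geq4.3$ and $Y\leq4+40\la$. Then the bracket is at most $0.9+18.3\la+70.5\la^2$, and the first polynomial exceeds this by more than $1$.
\end{proof}

The largest flux density that the profile can produce through a level set where $r=1$ is
\[
\Phi(H,\alpha)=\sup\big\{(h-H)\,Mf(\ro\alpha)+\psi\big\},
\]
the supremum being taken over both branches.

\begin{lemma}\label{lem:Phi}
For $H\geq n$ we have $\Phi(H,\alpha)\leq Cf(\alpha)$. Moreover $\Phi(2n,\alpha)=c$, and $\Phi(H,\alpha)<c$ for $H>2n$. As $H\to2n$,
\[
\Phi(H,\alpha)\leq c-f(\alpha)(H-2n)+O\big((H-2n)^2\big),
\]
uniformly for bounded $\alpha$.
\end{lemma}

\begin{proof}
The expression to be maximized is $c-(H-2n)m-\Delta$. On the lower branch $\Delta=I\geq t^2$. On the upper branch $\Delta=2nf\big(8t^2+\frac32t^3(1+\la)\la^{-2}\big)$, and $\Delta/m\to2n$ as $\la\to0$. On both branches $m=f(\alpha)+O(t)$ as $t\to0$. The claims follow.
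\end{proof}

\section{\textbf{Regularization of the vector field}}\label{sec:regular}

The profile has corners, and $\cY$ degenerates as $Du\to0$ and as $r\to0$. We now remove these defects at the price of an arbitrarily small error in the flux. Below, $\kappa$ and $C$ denote positive constants which may depend on $n$ and $\eps$.

\begin{proposition}\label{prop:regular}
For every $\eps>0$ there are vector fields $\cY$, $F$ and functions $H_*$, $K\geq0$, $R$ depending on $(u,Du)$, and a horizontal field $\cT$ tangent to the level sets and affine in the second derivatives of $u$, with the following properties. Let $\cX$ be given by \eqref{eq:X}, and let
\[
\cE u=\divv\cY+KwH-R .
\]
\begin{itemize}
\item[(i)] In Euclidean coordinates on a bounded set, $\cE u=\sum a^{ik}\partial_i\partial_ku+a^0$ is uniformly elliptic. The $a^{ik}$ are $C^1$ functions of the point, of $u$ and of $Du$. Their derivatives are bounded, and those with respect to $Du$ are $O((1+|Du|)^{-1})$. The function $a^0$ is locally Lipschitz, $|a^0|\leq C(1+|Du|^2)$, and $|a^0|\leq C(1+|Du|)$ when $u\leq0$.
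\item[(ii)] Where $u\leq1$ and $w>0$, the divergence of $\cX$ involves only the derivatives of $u$ up to order two, and
\[
\divv\cX\geq2nQ+(H_*-H)\,\cE u .
\]
Moreover $w|\cX|$ is bounded in terms of the $C^2$ norm of $u$.
\item[(iii)] Where $|Du|$ is small enough, $K=0$ and
\[
\cY=\beta_1\gh u+\beta_2(Tu)T,\qquad F=\beta_3\cY+R\nu,\qquad |\cT|\leq C(|B|+|\alpha|),
\]
where the $\beta_i$ and $R$ are smooth positive functions of $u$. There the term $\kappa w\,(|B|^2+\alpha^2+|\gs\log w|^2)$ can be added to the right side of \emph{(ii)}.
\item[(iv)] Where $u=1$ we have $\ip{\cY,\nu+\alpha T}\geq0$ and, for every number $\bar H\in[n,4n]$,
\[
\ip{F-\bar H\cY,\nu+\alpha T}\leq\Phi(\bar H,\alpha)+2\eps\,(1+|\alpha|).
\]
\end{itemize}
\end{proposition}

\begin{proof}
We start from the profile of Section~\ref{sec:profile}, parameterized by $\tau=-\log\vp$. Until Step~7 we take $r=u\in(0,1]$, and we state all estimates after dilating so that $r=1$. A cut-off function of $\tau$ is called \emph{slow} if its first two derivatives are sufficiently small. With this parameter $\Theta$ is comparable to $f^2$, and $\xi$, $\ro H_*$, $k_1$, $k_2$, $l_0$, $y_0$, $z_0$ are bounded along the whole profile, uniformly in $a$.

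\emph{Step 1: a strict inequality.} We add $\eps\nu$ to $F$. This increases the flux density by $\eps$. For $H=H_*$ it increases $\cP$ by
\begin{equation}\label{eq:slack}
\eps\,r^{-1}(h+x)\,\vp f,
\end{equation}
where $r\leq1$ is the value before the dilation. This is at least $\kappa Uf$, except on the part $\la\leq1/2$ of the upper branch, where Proposition~\ref{prop:upper} gives the same bound. Let $\cQ_0$ be the sum of the diagonal terms of $\cQ$. Before the addition we had both $\cP\geq0$ and $\cP\geq U(\kappa\cQ_0-C)$. Hence now
\begin{equation}\label{eq:strict}
\cP\geq\kappa\,U(f+\cQ_0)\qquad\text{when }H=H_* .
\end{equation}

\emph{Step 2: the corners.} At $s=0.4$ we mollify $x_0$. The only coefficient that jumps there is $\varkappa$, and it stays close to the interval between its one-sided values. So \eqref{eq:strict} persists.

At $\tau=0$ the functions $h-2n$ and $\psi-c$ vanish to second order. We multiply them by a cut-off which vanishes near $\tau=0$, equals $1$ outside a tiny interval, and is slow as a function of $\log|\tau|$. Up to small errors, $|\varkappa|$ does not increase and the other coefficients do not change. Now $x\equiv0$ near $\tau=0$, and there we mollify $W$, $\ro$, $g$ and $\varpi$. The coefficients of $\cP$ are affine in $(\dot W,\dot g,\dot\varpi)$, and $j$ is continuous. So the new $\cP$ is close to a convex combination of its one-sided limits, and \eqref{eq:strict} persists again.

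\emph{Step 3: constant coefficients for small $s$.} As $s\to0$ we have $W\to1/6$, $\ro\to0$, $U/\vp\to1/4$, and
\begin{equation}\label{eq:small}
\cP\geq\vp f\,(H_*\psi-C_0)+\kappa U\cQ_0,\qquad \psi\geq5,
\end{equation}
for some constant $C_0\geq2nQ$. Fix $h_0>C_0$. In the range $s\leq s_0$, with $s_0$ very small, we let $h$ increase slowly from $2n$ to $h_0$ as $s$ decreases. The increment $\Delta H_*$ of $H_*$ is at least $-|\dot h|$. The quantities $\xi$, $\ro H_*$, $\mu_\tau$ and $\varkappa$ change by $O(h_0s_0)$. Thus $\cP$ changes by $\vp f\psi\,\Delta H_*$ plus a small multiple of $U(f+\cQ_0)$, and \eqref{eq:strict} persists.

Once $h=h_0$, we multiply $x_0$ by a slow cut-off and redefine $I$ accordingly, so that $\psi$ becomes constant. The bounds of Step~1 in the proof of Proposition~\ref{prop:lower} remain valid up to small errors, and so \eqref{eq:small} gives \eqref{eq:strict}. For all smaller $s$ we have $x=0$, $\mu=0$ and $H_*=h_0$.

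\emph{Step 4: arbitrary $H$.} Let $\delta=\ro(H-H_*)/(2n)$. By Proposition~\ref{prop:formula},
\[
\cP=\cP|_{H=H_*}+(H-H_*)\,\hat R+U\big(\delta\,(\fl-Nk_1\fy-Nk_2\fz)+c\,\delta^2\big),
\]
where $\hat R=\partial\cP_0/\partial H$ at $H=H_*$ depends only on $(u,Du)$. As $|a|\to\infty$, every mixed term in $\fl,\fy,\fz,\delta$ other than $\delta\fl$ becomes negligible with respect to the diagonal terms. The form $\fl^2+\delta\fl+c\delta^2$ is positive definite. The linear terms cost $O(U)$, whereas $\cP_0\geq\kappa Uf$ at $H=H_*$. Hence there is $a_0$ such that
\begin{equation}\label{eq:goal}
\cP\geq(H-H_*)\,\hat R-K(H-H_*)^2+\kappa\,\cG,\qquad \cG:=U+W|B|^2+\cG_1,
\end{equation}
holds with $K=0$ for $|a|\geq a_0$. For $|a|\leq a_0$ it follows from \eqref{eq:strict} if $K$ is a large constant. We take for $K$ a smooth function of $a$ with compact support.

\emph{Step 5: a second tangent field.} Consider
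\[
\cT'=\tfrac32\,W\alpha Z-\tfrac1NJ\big(\tfrac72\,Wv+\mu_C\big).
\]
With $\cT'$ in place of $\cT$, and leaving aside the term $\eps\nu$, the remainder \eqref{eq:P} becomes
\begin{align*}
\cP'&=r'\cD+H(\vp f\psi-Wx)-2nQ\vp f+W\mathcal K+\cG_1\\
&\quad-\ip{\gs W,\tfrac12\alpha Z+\tfrac7{2N}Jv}+\tfrac1N\big(\mu(E)+\tr d\mu\big),
\end{align*}
where, by \eqref{eq:divZ} and \eqref{eq:gauss},
\[
\mathcal K=|B|^2+\tfrac72(k^2-kl)+\tfrac7{2N}\big(|v|^2+|B_+|^2-|B_-|^2\big)+(n-\tfrac32)\,\alpha^2 .
\]
Since $N\geq4$, we have $\mathcal K\geq\kappa(|B|^2+\alpha^2)$. At both ends of the profile $\omega$, $\xi$, $\mu_\tau$ and $\varkappa$ tend to zero. So there the second line of $\cP'$ is negligible with respect to $W\mathcal K+\cG_1$.

For small $s$ we have $H_*\vp f\psi-2nQ\vp f+\cD\geq U$. For small $\la$ we have $\cD\geq c+2n(e-\la M)f\geq c$, and
\[
H_*(\vp f\psi-Wx)-2nQ\vp f\geq\vp\,(4n^2\la e-2nQ)-2nQ\vp\,\alpha^2 .
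\]
The first term on the right is positive because $\la e\to3/2$. The second is absorbed by $W\mathcal K$. Thus, near both ends, $\cP'$ satisfies \eqref{eq:goal} with $K=0$ and $\hat R=\vp f(\psi+\eps/r)-Wx$, and a further term $\kappa\alpha^2$ is left over. For small $\la$ the same inequality holds for every $r'\geq0$ if we omit $\kappa\cG$.

Near each end we replace $\cT$ by $(1-\zeta)\cT+\zeta\cT'$, with $\zeta$ a slow cut-off, and we interpolate $\hat R$ in the same way. The new term $\dot\zeta\ip{\gs\tau,\cT'-\cT}$ is bounded by $C|\dot\zeta|\,\cG$, so \eqref{eq:goal} persists. Once $\zeta=1$ we cut off $K$.

\emph{Step 6: ellipticity at $Du=0$.} For very small $s$, the field $F$ is $h_0\cY$ plus a constant multiple of $\nu$, and $\cT=\cT'$. By Lemma~\ref{lem:bochner}, the formula for $\cP'$ then holds for any field $\cY=w(W\nu+\bar\eta T)$ with the same behavior under dilations.

We first add to $\cY$ the field $\eps'\zeta(\tau)(Tu)T$, where $\zeta$ is supported in this range and equals $1$ near $s=0$. Where $\zeta=1$, this adds $\eps'|\gs Tu|^2/w^2$ to $\cG_1$. On the remaining compact interval of values of $\tau$ it is a small perturbation, if $\eps'$ is small.

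The original $\cY$ differs from $\frac16\gh u$ by a field whose derivatives with respect to $Du$ are $O(s)$. We cut off this difference at values of $s$ much smaller than $\eps'$. By \eqref{eq:G1} this is again a small perturbation. Now (iii) holds.

\emph{Step 7: the function $r$.} Let $r(u)$ be smooth and bounded, with $0\leq r'\leq1$, such that $r=r_0$ for $u\leq0$ and $r=u$ on $[2r_0,1]$. Where $u\leq2r_0$ we lose the term $(1-r')\cD$. For small $\la$ this was allowed for in Step~5. On the rest of the profile $\cD\leq C\vp f$ and $h+x\geq\kappa$, so that \eqref{eq:slack} compensates the loss if $r_0$ is small enough.

We set $R=w\hat R+KwH_*$. Then (ii) follows from \eqref{eq:main} and \eqref{eq:goal}. Steps~2, 3 and 6 change the flux density by an arbitrarily small multiple of $1+|\alpha|$, which gives (iv).

It remains to check (i). Let $\sigma\neq0$ and $z\in\mathbb C^n$. Then
\[
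|z|\,f(\sigma/|z|)=\tfrac\pi2|\sigma|+|z|-\sigma\arctan(|z|/\sigma)
\]
is a $C^{2,1}$ function of $(z,\sigma)$ across $z=0$. By \eqref{eq:tau} and $a\eta=f^2-1$, it follows that $\cY$ is a $C^{2,1}$ function of $(u,Du)$, and that $R$ is locally Lipschitz. The symmetric part of the derivative of $\cY$ with respect to $Du$ is $r^2W$ times the identity on $C\oplus\rr Z$. On the plane of $\nu$ and $T$ it is the form appearing in the first line of \eqref{eq:G1}, which we have shown to be positive definite, uniformly in $a$. The principal part of $KwH$ is nonnegative, and $K$ vanishes near $\{w=0\}$. Finally, for large $|Du|$ the field $\cY$ is a positively $1$-homogeneous function of $Du$ multiplied by $W$, with $W\to9/2$, and $R=O(|Du|)$. This yields the growth conditions.
\end{proof}

\section{\textbf{An inequality of Heintze--Karcher type}}\label{sec:hk}

\begin{theorem}\label{th:hk}
Let $\Om\subset\hh^n$, $n\geq3$, be a bounded open set whose boundary $\Sg$ is of class $C^2$ and has $H\geq n$ on $\Sg-\Sg_0$. Then
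\[
2nQ\,V(\Om)\leq\int_\Sg\Phi\big(\min\{H,4n\},\alpha\big)\,dA .
\]
\end{theorem}

\begin{proof}
Fix $\eps>0$ and take the objects given by Proposition~\ref{prop:regular}. We suppose first that $\Sg$ is smooth, with no condition on $H$.

\emph{Step 1: the Dirichlet problem.} We claim that there is $u\in C^2(\overline\Om)$ with
\[
\cE u=0\quad\text{in }\Om,\qquad u=1\quad\text{on }\Sg .
\]
Consider a solution of this problem with $a^0$ multiplied by a constant in $(0,1]$. By (iii) we have $\sum a^{ik}\partial_i\partial_ku>0$ where $|Du|$ is small. Hence $u$ has no interior maximum, and $u<1$ in $\Om$. On $\{u<0\}$ the term $a^0$ grows at most linearly, so $u$ is bounded from below by \cite[Theorem~10.3]{gt}.

We now use the estimates of O.~A.~Ladyzhenskaya and N.~N.~Ural'tseva \cite{lu}. For a uniformly elliptic quasilinear equation with the growth conditions in (i) and constant boundary values, they bound a $C^{1,\gamma}(\overline\Om)$ norm of the solution in terms of $\sup|u|$, the structure constants and the $C^2$ character of $\Sg$. The claim follows from the Leray--Schauder theorem \cite[Theorem~11.4]{gt}.

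By Hopf's lemma $Du\neq0$ on $\Sg$. So the critical set of $u$ is a compact subset of $\Om$, and $u$ is smooth near it by (iii). The set $\{w=0\}$ has measure zero. Indeed, at almost every one of its points the derivatives of $\gh u$ vanish. Then $Tu=0$ there by \eqref{eq:torsion}, and so all second derivatives of $u$ vanish almost everywhere on the set. This contradicts $\divv\cY=R>0$ unless the set is null.

\emph{Step 2: integration.} Let us prove that
\begin{equation}\label{eq:flux}
2nQ\,V(\Om)\leq\int_\Sg\ip{F-H\cY,\nu+\alpha T}\,dA .
\end{equation}
Let $\zeta_\delta=\zeta(w/\delta)$, where $\zeta$ is smooth and nondecreasing, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Both $\cX$ and its divergence involve only derivatives of $u$ up to order two. So the divergence theorem applies to $\zeta_\delta\cX$, by approximation of $u$ in $C^2(\overline\Om)$:
\begin{equation}\label{eq:cut}
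\int_\Om\zeta_\delta\divv\cX=\int_\Sg\zeta_\delta\ip{F-H\cY,\nu+\alpha T}\,dA-\int_\Om\cX(\zeta_\delta).
\end{equation}
The boundary integral converges as $\delta\to0$, by \eqref{eq:rank} and $|H|\leq C/w$.

Let $0\leq\phi\leq1$ be a smooth function which equals $1$ near the critical set and is compactly supported in the part of $\Om$ where (iii) holds. By (ii) and \eqref{eq:rank},
\[
\int_\Om(1-\phi)\,|\cX(\zeta_\delta)|=O(\delta^{n-2}).
\]
On the support of $\phi$ we use \eqref{eq:dnu} and the equation $\divv\cY=R$ to write
\[
\cX=\big(\beta_1\gh w+\beta_2(Tw)T\big)+\big(\nabla_T\Xi-(\divv\Xi)\,T\big)+\cX_0+w\,(\cT-2\beta_1\alpha Z),
\]
where $\Xi=\beta_2(Tu)\nu$ and $\cX_0$ is Lipschitz. We examine the contribution of each term to $-\int\phi\,\cX(\zeta_\delta)$. That of the first is nonpositive. After integration by parts, that of the second is bounded by $C\int|D\phi||D\zeta_\delta|=O(\delta^{n-1})$. That of the third tends to $\int\divv(\phi\cX_0)=0$.

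The fourth term is horizontal and tangent to the level sets. Its contribution is therefore at most
\[
\Lambda_\delta=C\int_{\{\delta<w<2\delta\}}\phi\,w\,\big(|B|^2+\alpha^2+|\gs\log w|^2\big)\leq\frac C\delta\int_{\{w<2\delta\}}\phi\,|D\gh u|^2 .
\]
The right side is bounded. To see it, let $u_i$ be a component of $\gh u$ and $\bar u_i$ its truncation at $\pm2\delta$. Then $\int\phi\,|D\bar u_i|^2=-\int\bar u_i\divv(\phi\,Du_i)=O(\delta)$.

By \eqref{eq:cut}, (ii) and (iii), it follows that the integrand of $\Lambda_\delta$ is integrable on $\Om$. Hence $\Lambda_\delta\to0$. As $\divv\cX\geq2nQ$, we get \eqref{eq:flux}.

\emph{Step 3: approximation.} Now let $\Sg$ be as in the statement, and choose smooth boundaries $\Sg_i$ converging to $\Sg$ in $C^2$. For fixed $\eps$, the gradients of the corresponding solutions are uniformly bounded, and so are $F$ and $\cY$. By \eqref{eq:rank}, the mean curvatures of the $\Sg_i$ are uniformly integrable with respect to Riemannian area. They converge to $H$ away from $\Sg_0$. Thus \eqref{eq:flux} and (iv) give in the limit
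\[
2nQ\,V(\Om)\leq\int_\Sg\Phi\big(\min\{H,4n\},\alpha\big)\,dA+2\eps\int_\Sg(1+|\alpha|)\,dA .
\]
We conclude by letting $\eps\to0$.
\end{proof}

\section{\textbf{Compact embedded hypersurfaces with constant mean curvature}}\label{sec:main}

By the Minkowski formula, a boundary with $H\equiv2n$ gives equality in Theorem~\ref{th:hk}. We identify it by taking the first variation of the inequality.

\begin{theorem}[Alexandrov theorem in $\hh^n$]\label{th:alexandrov}
Let $\Sg$ be a compact, connected, embedded $C^2$ hypersurface in $\hh^n$, $n\geq3$, whose mean curvature is constant outside the singular set. Then $\Sg$ is a Pansu sphere.
\end{theorem}

\begin{proof}
Let $\Om$ be the region enclosed by $\Sg$. By Proposition~\ref{prop:known}(i) the mean curvature is positive. After a dilation we may assume that $H=2n$, and then $2nQ\,V(\Om)=cA(\Sg)$. In this proof $\theta$, $b$ and $f$ are evaluated at $\alpha$.

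Let $\Sg_t$ be the image of $\Sg$ under the flow of a smooth vector field. Let $\phi$ be the product of this field with $\nu+\alpha T$, and $H_t$ the mean curvature of $\Sg_t$, pulled back to $\Sg$. For any $C^1$ function $\zeta$ with compact support in $\Sg-\Sg_0$ we have
\begin{equation}\label{eq:weak}
\frac d{dt}\Big|_{t=0}\int_\Sg\zeta H_t\,dA=\int_\Sg\big(\ip{\gs\zeta,\gs\phi}-q\,\zeta\phi\big)\,dA .
\end{equation}
Indeed, on a smooth hypersurface this follows from \eqref{eq:jacobi}, with an extra term coming from the tangential part of the field. After an integration by parts, that term is the integral of $H-2n$ times a bounded function. So \eqref{eq:weak} is obtained by $C^2$ approximation. Applying it to vertical translations, we find that $L\alpha=0$ weakly on $\Sg-\Sg_0$.

Now let the field be supported away from $\Sg_0$, and let $\Om_t$ be the region enclosed by $\Sg_t$. Theorem~\ref{th:hk} and Lemma~\ref{lem:Phi} give
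\[
2nQ\,V(\Om_t)\leq cA(\Sg_t)-\int_\Sg f\,(H_t-2n)\,dA+o(t),
\]
with equality at $t=0$. The derivatives of volume and area at $t=0$ are $\int\phi\,dA$ and $2n\int\phi\,dA$. Since $t$ may have either sign, \eqref{eq:weak} shows that $Lf=2n$ weakly on $\Sg-\Sg_0$.

Put
\[
B^\circ=B-\mathrm{Id}-Z\otimes Z,\qquad \mathbf a=\gs\theta+Z .
\]
By the chain rule, $L\alpha=0$ and \eqref{eq:f}, we have $Lf=bq+2b^2|\gs\alpha|^2$. As $\tr B^\circ=0$, the equation $Lf=2n$ becomes the pointwise identity
\begin{equation}\label{eq:point}
b\,|B^\circ|^2+2b\ip{B^\circ Z,Z}+2|\mathbf a|^2=0 .
\end{equation}
In particular $B^\circ$ and $\gs\theta$ are bounded.

Since $B^\circ Z=E+NZ$, equations \eqref{eq:divZ} and \eqref{eq:divE} show, again by approximation, that $\divv_\Sg(B^\circ Z)=0$ weakly. Hence \eqref{eq:point} can be written as
\[
b\,|B^\circ|^2+2b\ip{B^\circ Z,\mathbf a}+2|\mathbf a|^2=\divv_\Sg(f'B^\circ Z).
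\]
The left side is the positive definite form that also appears in \cite{ckl}. We integrate against a function of $\theta$ which equals $1$ for $|\alpha|\leq i$, vanishes for $|\alpha|\geq2i$, and has derivative $O(i)$. The right side contributes at most $C\int_{\{|\alpha|\geq i\}}|\alpha|\,dA$, which tends to zero as $i\to\infty$. Therefore $B^\circ=0$ and $\mathbf a=0$. By Proposition~\ref{prop:known}(ii), $\Sg$ is a Pansu sphere.
\end{proof}

\begin{theorem}\label{th:volume}
Let $\Om\subset\hh^n$, $n\geq3$, be a bounded open set with $C^2$ boundary $\Sg$. If $H\geq H_0>0$ on $\Sg-\Sg_0$, then
\[
(2n+1)\,A(\Sg)\geq(2n+2)\,H_0\,V(\Om).
\]
Equality holds if and only if every component of $\Sg$ is a Pansu sphere of mean curvature $H_0$.
\end{theorem}

\begin{proof}
After a dilation, $H_0=2n$. By Theorem~\ref{th:hk} and Lemma~\ref{lem:Phi} we have $2nQ\,V(\Om)\leq cA(\Sg)$, and equality forces $H\equiv2n$. In that case Theorem~\ref{th:alexandrov} applies to each component of $\Sg$. The converse is the Minkowski formula.
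\end{proof}

\begin{remark}\label{re:two}
The identities of Sections~\ref{sec:identities} and \ref{sec:fields} are valid for $n=2$ as well. The hypothesis $n\geq3$ is used in the estimates of Section~\ref{sec:profile}, in Step~5 of the proof of Proposition~\ref{prop:regular}, and in the cut-off argument of Theorem~\ref{th:hk}. We make no claim about $\hh^2$.
\end{remark}

\end{document}
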